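\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\def\Ent{{\rm Ent}}
\def\E{\mathcal E}
\def\R{\mathbb R}
\def\e{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Local gradient estimate without uniform convexity]{Local gradient estimate on Finsler manifolds and $CD(K,N)$ spaces without uniform convexity or smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Cheng-Yau estimate for positive $p$-harmonic functions, $1<p<\infty$, on every forward complete Finsler measure space with $Ric_N\geq -K$. The constant depends only on $N$, $p$ and the reversibility of the metric, and the last dependence is necessary. The same proof gives the estimate, with a constant $C(N,p)$, on every $CD(-K,N)$ space. In particular, harmonic functions on such spaces are locally Lipschitz.
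\end{abstract}

\maketitle

\section{Introduction}

On a complete Riemannian manifold with $Ric\geq -K$, a positive harmonic function on a ball of radius $2R$ satisfies $|\nabla\log u|\leq C_n(1+\sqrt KR)/R$ on the concentric ball of radius $R$. This is the estimate of Yau \cite{Y} and Cheng-Yau \cite{CY}. C.~Xia extended it to Finsler structures $F$ that are \emph{uniformly convex} and \emph{uniformly smooth}, meaning that
\begin{equation}\label{unif}
\lambda F^2(x,W)\leq g_V(W,W)\leq \Lambda F^2(x,W)\quad\text{for all }V,W\in T_xM,\ V\neq0.
\end{equation}

\medskip
\noindent{\bf Theorem A} (\cite{X}). {\it Let $(M^n,F,m)$ be a forward complete, noncompact Finsler measure space satisfying \eqref{unif} and $Ric_N\geq -K$, where $N\in[n,\infty)$ and $K\geq0$. Every positive harmonic function $u$ on $B^+_{2R}(o)$ satisfies
$$F(x,\nabla(\pm\log u))\leq C(N,\lambda,\Lambda)\frac{1+\sqrt KR}{R}\quad\text{in }B_R^+(o).$$}

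Theorem A has been extended to $p$-eigenfunctions by Q.~Xia \cite{XQ}, and gradient estimates under bounds on $Ric_\infty$ or under integral curvature bounds were obtained by Cheng-Feng \cite{CF1,CF2}. These results all keep \eqref{unif}. On singular spaces, the estimate is due to Zhang-Zhu \cite{ZZ} for Alexandrov spaces and to Jiang \cite{J} for $RCD$ spaces. Schulz-Violo \cite{SV} recently treated $p$-harmonic functions on $RCD$ spaces, extending the Riemannian result of Wang-Zhang \cite{WZ}. In these spaces the norms are infinitesimally Hilbertian. To our knowledge, even the local Lipschitz continuity of harmonic functions was not known under the curvature-dimension condition of Lott-Villani \cite{LV} and Sturm \cite{St} alone.

The purpose of this paper is to show that no assumption on the shape of the norms is needed. Our main results are the following two theorems.

\begin{theorem}\label{main1}
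Let $(M^n,F,m)$ be a forward complete Finsler measure space with $Ric_N\geq-K$, where $N\in[n,\infty)$ and $K\geq0$. Let $1<p<\infty$, and let $u$ be a positive $p$-harmonic function on $B^+_{2R}(o)$. Let $\rho\geq1$ be any number with $F(x,-V)\leq\rho F(x,V)$ for all $x\in B^+_{2R}(o)$ and $V\in T_xM$. Then
$$\max\{F(x,\nabla\log u),F(x,\nabla(-\log u))\}\leq C(N,p,\rho)\frac{1+\sqrt KR}{R}\quad\text{in }B^+_R(o).$$
\end{theorem}

\begin{theorem}\label{main2}
Let $(X,d,m)$ be a $CD(-K,N)$ space, where $N\in(1,\infty)$ and $K\geq0$. Let $1<p<\infty$, and let $u$ be a positive $p$-harmonic function on $B_{2R}(o)$. Then $u$ is locally Lipschitz, and
$$\limsup_{y\to x}\frac{|\log u(y)-\log u(x)|}{d(x,y)}\leq C(N,p)\frac{1+\sqrt KR}{R}\quad\text{for all }x\in B_R(o).$$
\end{theorem}

The definitions are recalled in Section 2.

\medskip
\noindent{\bf Remarks.}
\begin{itemize}
\item[(i)] A number $\rho$ as in Theorem \ref{main1} always exists, because closed forward balls are compact. Under \eqref{unif} one may take $\rho=\sqrt\Lambda$, so Theorem A is a special case. For reversible $F$ and $p=2$, the constant depends on $N$ alone, as in the Riemannian case.
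\item[(ii)] Theorem \ref{main2} assumes neither infinitesimal Hilbertianity nor any non-branching condition. The energy need not be strictly convex or differentiable.
\item[(iii)] The constant in Theorem \ref{main1} is at least $\rho/2$ (Example \ref{ex1}). If the reversibility is unbounded, the global bound obtained by letting $R\to\infty$ can fail (Example \ref{ex2}). We do not determine the optimal growth of the constant in $\rho$.
\item[(iv)] For entire positive harmonic functions on a Riemannian $N$-manifold, Li-Wang \cite{LW} proved the sharp bound $|\nabla\log u|\leq\sqrt{(N-1)K}$. This bound is false on $CD(-K,N)$ spaces (Example \ref{ex3}).
\end{itemize}
\medskip

The proof of Theorem A applies Moser's iteration to the Bochner formula of Ohta-Sturm \cite{OS2}. It needs \eqref{unif} because the linearized operator must be uniformly elliptic. We do not linearize. Instead we compare $u$ with the largest $L$-Lipschitz function $w_L$ below it. The curvature bound makes $w_L$ almost superharmonic on $E_L=\{w_L<u\}$. It follows that $|Du|$ is close to $L$ on most of $E_L$. The sets $E_L$ are nested, and $|Du|$ cannot be close to two different numbers, so the measure of $E_L$ drops quickly as $L$ grows. De Giorgi's iteration then shows that $E_L$ misses a smaller ball for a controlled value of $L$.

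The principle that inf-convolutions preserve Laplacian upper bounds under a lower curvature bound is known for Alexandrov spaces \cite{ZZ} and for $RCD$ spaces, where Mondino-Semola \cite{MS} proved it using the linear heat flow. We derive the version we need from the convexity of the entropy alone. For this we use a penalized transport problem in the spirit of Jordan-Kinderlehrer-Otto \cite{JKO}, and we differentiate the entropy along geodesics as in \cite{AGS,G}. A different approach to Finsler gradient bounds that avoids the Bochner formula, based on two-point functions, is due to Andrews-Xiong \cite{AX}.

We record three consequences. Here $|Du|$ stands for $F(x,\nabla u)$, or for the minimal weak upper gradient.

\begin{corollary}\label{c1}
In the setting of either theorem, every $p$-harmonic function $u$ on $B^+_{2R}(o)$, of any sign, satisfies
$$|Du|\leq C\frac{1+\sqrt KR}{R}\,\operatorname*{osc}_{B^+_{2R}(o)}u\quad\text{in }B_R^+(o).$$
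\end{corollary}

\begin{corollary}\label{c2}
Let $K=0$, and in the Finsler case assume that the reversibility is bounded. An entire $p$-harmonic function is constant if it is positive or has sublinear growth. It is globally Lipschitz if it has at most linear growth.
\end{corollary}

\begin{corollary}\label{c3}
For every norm $\|\cdot\|$ on $\R^n$ and every $1<p<\infty$, local minimizers of $\int\|Du\|^pdx$ are locally Lipschitz. They satisfy the estimate of Corollary \ref{c1}, on balls of the dual norm, with $K=0$ and $C=C(n,p)$.
\end{corollary}

For the $\ell^p$ norm with $p\geq2$, Lipschitz continuity was proved by Bousquet-Brasco-Leone-Verde \cite{BBLV}.

Section 2 collects the background. Section 3 proves the superharmonicity of $w_L$. Section 4 contains the iteration and the proofs of the results above, and Section 5 contains the examples.

\section{Preliminaries}

\subsection{Finsler measure spaces and $CD$ spaces}

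A Finsler measure space $(M^n,F,m)$ is a connected manifold, $n\geq2$, with a smooth positive measure $m$ and a Finsler structure $F$. Thus $F$ is smooth off the zero section and positively $1$-homogeneous, and the fibre Hessian $g_V$ of $F^2/2$ is positive definite at every $V\neq0$. The distance $d$ may be asymmetric, and $B_r^+(x)=\{y:d(x,y)<r\}$. Forward completeness implies that closed forward balls are compact and that minimal geodesics exist. The dual norm is $F^*(x,\xi)=\sup\{\xi(V):F(x,V)\leq1\}$, and $F(x,\nabla u)=F^*(x,Du)$.

Along the geodesic $\eta$ with $\dot\eta(0)=V$, write $m=e^{-\Psi}{\rm vol}_{g_{\dot\eta}}$. Ohta's weighted Ricci curvature \cite{Oh1} is
$$Ric_N(V)=Ric(V)+(\Psi\circ\eta)''(0)-\frac{(\Psi\circ\eta)'(0)^2}{N-n},$$
understood as a limit when $N=n$. We write $Ric_N\geq-K$ if $Ric_N(V)\geq-KF^2(V)$ for all $V$.

By a $CD(-K,N)$ space we mean a complete separable metric space, with a locally finite measure of full support, that satisfies Sturm's condition \cite{St}. Such a space is proper and geodesic and satisfies the Bishop-Gromov inequality \cite{St}. It supports a local weak $(1,1)$-Poincar\'e inequality with constants controlled by $N$ and $K$ \cite{Ra}. In this case $B_r^+=B_r$, and we put $\rho=1$.

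We treat both settings at once and write $(X,d,m)$ for either. Geodesics are minimal and have constant speed on $[0,1]$. ``Lipschitz'' means Lipschitz on compact sets. We fix $o\in X$ and write $B_r=B_r^+(o)$.

\subsection{Differentials and $p$-harmonic functions}

On a $CD(-K,N)$ space, Cheeger's theory \cite{Ch} provides a measurable finite-dimensional cotangent bundle with norms $F^*$, and a linear differential $D$ such that $F^*(Df)$ is the minimal $p$-weak upper gradient of $f\in W^{1,p}_{\rm loc}$. As on a manifold, $D$ obeys the Leibniz and chain rules, and $Df=Dg$ a.e.\ on $\{f=g\}$. In both settings we write
$$|Df|=F^*(x,Df),\qquad \E(f)=\frac12\int_{B_4}|Df|^2dm.$$
The quantity $|Df|$ is convex and positively homogeneous in $f$, but need not be even. We use the following standard facts; see \cite{Ch,BB} for the metric case.

\begin{itemize}
\item[(D1)] On Lipschitz functions, $\E$ is lower semicontinuous in $L^2(B_4)$, and $\E(\max\{f,g\})+\E(\min\{f,g\})=\E(f)+\E(g)$.
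\item[(D2)] A continuous function $0\leq\phi\in W^{1,p}$ with compact support in an open set $U$ is a $W^{1,p}$-limit of nonnegative Lipschitz functions with compact support in $U$.
\item[(D3)] If $f$ is Lipschitz, then for a.e.\ $x$
$$|Df|(x)=\limsup_{y\to x}\frac{(f(y)-f(x))_+}{d(x,y)}=\limsup_{y\to x}\frac{(f(x)-f(y))_+}{d(y,x)}.$$
We call these limits the \emph{forward} and \emph{backward slopes}, and we call such an $x$ \emph{regular} for $f$.
\end{itemize}
On a manifold, (D3) is Rademacher's theorem. On a $CD$ space, both slopes are upper gradients bounded by the pointwise Lipschitz constant, and the latter equals $|Df|$ a.e.\ by \cite[Theorem 6.1]{Ch}.

A function $u\in W^{1,p}_{\rm loc}(\Omega)$ is \emph{$p$-harmonic} if
$$\int_{\supp\phi}|Du|^pdm\leq\int_{\supp\phi}|D(u+\phi)|^pdm$$
for all $\phi\in W^{1,p}$ with compact support in $\Omega$. We always take the continuous representative. On a Finsler manifold the definition is equivalent to the weak equation ${\rm div}_m(F(\nabla u)^{p-2}\nabla u)=0$, and solutions are $C^1$ \cite{OS1,T}.

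\begin{lemma}\label{lin}
Let $f$ be Lipschitz with $|Df|=L$ a.e.\ on an open set $U\subset B_4$. Fix a sign $\pm$ and a number $a\in\R$. Suppose that each Lipschitz $\phi\geq0$ with compact support in $U$ satisfies $\E(f\pm\tau\phi)-\E(f)\geq a\tau\int\phi\,dm$ for all small $\tau>0$. Then
$$L\int_U\big(|D(f\pm\phi)|-L\big)dm\geq a\int\phi\,dm$$
for every continuous $0\leq\phi\in W^{1,p}$ with compact support in $U$.
\end{lemma}

\begin{proof}
For Lipschitz $\phi$, insert $|D(f\pm\tau\phi)|\leq L+\tau(|D(f\pm\phi)|-L)$, divide by $\tau$ and let $\tau\to0$. The general case follows from (D2).
\end{proof}

\subsection{Consequences of the curvature bound}

For compactly supported probability measures, put $\Ent(\varrho m)=\int\varrho\log\varrho\,dm$, with $\Ent=+\infty$ for measures that are not absolutely continuous. Let $W^2(\mu_0,\mu_1)$ be the minimum of $\int d(x,y)^2d\sigma$ over couplings $\sigma$. The entropy is weakly lower semicontinuous among measures on a fixed compact set.

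\begin{theorem}[\cite{St}, \cite{Oh1}; see also \cite{V}]\label{conv}
Let $\mu_0,\mu_1$ have compact support and finite entropy. There is a probability measure $\pi$ on geodesics such that the law of $(\gamma_0,\gamma_1)$ is an optimal coupling of $\mu_0$ and $\mu_1$, and the laws $\mu_s$ of $\gamma_s$ satisfy
$$\Ent(\mu_s)\leq(1-s)\Ent(\mu_0)+s\,\Ent(\mu_1)+\frac K2s(1-s)W^2(\mu_0,\mu_1).$$
\end{theorem}

Until the end of the proof of Theorem \ref{lip} we work in the \emph{normalized situation}:
$$K\leq1,\quad F(x,-V)\leq\rho F(x,V)\ \text{ on }B_5,\quad u\text{ is $p$-harmonic in }B_5.$$
Constants $c,C>0$ depend only on $N,p,\rho$.

\begin{theorem}\label{harn}
There is $\alpha=\alpha(N,p,\rho)\in(0,1]$ such that the following hold.
\begin{itemize}
\item[(a)] $m(B^+_r(y))\geq c\,r^Nm(B_4)$ for $y\in B_2$ and $r\leq1$.
\item[(b)] If $u>0$, then $u\leq Cu(o)$ on $\overline{B_4}$.
\item[(c)] If $0\leq u\leq1$ on $\overline{B_4}$, then $|u(y)-u(y')|\leq Cd(y,y')^\alpha$ for $y\in B_2$ and $d(y,y')\leq1$.
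\end{itemize}
\end{theorem}

\begin{proof}
Part (a) is the Bishop-Gromov inequality \cite{St,Oh1}, since $B_4\subset B^+_{2\rho+4}(y)$.

By Kinnunen-Shanmugalingam \cite{KS}, $Q$-quasiminimizers of the $p$-energy satisfy Harnack and H\"older estimates on balls where doubling and a weak $(1,1)$-Poincar\'e inequality hold. The constants depend only on $p$, $Q$ and the doubling and Poincar\'e constants. On $CD$ spaces this gives (c), and it gives (b) after chaining small balls along geodesics from $o$.

In the Finsler case we apply the same result to $\hat F(V)=\max\{F(V),F(-V)\}$, on balls of radius at most $c$ centred in $\overline{B_4}$. Since $F\leq\hat F\leq\rho F$ there, $u$ is a $\rho^p$-quasiminimizer, and doubling follows from Bishop-Gromov. The Poincar\'e inequality is obtained as in \cite[Lemma 3.1]{X}, with first powers in place of squares. Namely, integrate
$$(f(y)-f(x))_+\leq d(x,y)\int_0^1|Df|(\gamma_{xy}(s))\,ds$$
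over pairs $x,y$ in a ball. By \cite[Theorem 7.3]{Oh1}, the map $y\mapsto\gamma_{xy}(s)$ has $m$-Jacobian at least $c$ for $s\geq1/2$. The same holds for $x\mapsto\gamma_{xy}(s)$ when $s\leq1/2$, because the reversed structure has the same Ricci bound. A change of variables gives the inequality.
\end{proof}

\section{Superharmonicity of the Lipschitz envelope}

Assume in addition that $0\leq u\leq1$ on $\overline{B_4}$. For $L\geq2\rho$ define
$$w_L(y)=\min_{x\in\overline{B_4}}\{u(x)+Ld(x,y)\},\qquad E_L=\{y\in B_3:w_L(y)<u(y)\}.$$
Then $w_L\geq0$, $w_L\leq u$ on $\overline{B_4}$, and $w_L(y')-w_L(y)\leq Ld(y,y')$. For $y\in E_L$ a minimizer $x$ differs from $y$, and $w_L$ grows at rate $L$ along a geodesic from $x$ to $y$. Hence (D3) gives
\begin{equation}\label{slope}
|Dw_L|=L\quad\text{a.e.\ on }E_L.
\end{equation}
Reversing a short geodesic shows that
\begin{equation}\label{inside}
x\in\overline{B_4},\quad y\in B_3,\quad Ld(x,y)\leq1\quad\Longrightarrow\quad x\in B_{7/2}.
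\end{equation}

This section proves the following weak form of the inequality $\Delta w_L\leq2K$ on $E_L$.

\begin{theorem}\label{super}
For every continuous $0\leq\phi\in W^{1,p}$ with compact support in $E_L$,
$$L\int_{E_L}\big(|D(w_L+\phi)|-L\big)dm\geq-2K\int\phi\,dm.$$
\end{theorem}

We begin with three lemmas. Put $c_t(x,y)=d(x,y)^2/2t$ for $t>0$.

\begin{lemma}\label{tangent}
Let $g\geq0$ be Lipschitz with compact support, and let $\mu_0=g^2m$ be a probability measure. Let $\pi$ be a probability measure on a family of uniformly Lipschitz curves in a compact set $Y$, such that $\gamma_0$ has law $\mu_0$. Then the laws $\mu_s$ of $\gamma_s$ satisfy
$$\liminf_{s\downarrow0}\frac{\Ent(\mu_s)-\Ent(\mu_0)}s\geq\int\frac2{g(\gamma_0)}\liminf_{s\downarrow0}\frac{g(\gamma_s)-g(\gamma_0)}s\,d\pi.$$
\end{lemma}

\begin{proof}
Let $k_s=(g^2+s^2)^{1/2}$. By Jensen's inequality,
$$\Ent(\mu_s)\geq2\int\log k_s\,d\mu_s-\log\int_Yk_s^2\,dm\geq2\int\log k_s\,d\mu_s-s^2m(Y).$$
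Also $\Ent(\mu_0)\leq2\int\log k_s\,d\mu_0$. So the difference quotient is at least
$$2\int\frac{\log k_s(\gamma_s)-\log k_s(\gamma_0)}s\,d\pi-s\,m(Y).$$
There is a constant $A$ with $|k_s(\gamma_s)-k_s(\gamma_0)|\leq As$. Since $k_s\geq s$, this gives $k_s(\gamma_0)\leq(1+A)k_s(\gamma_s)$. The integrand is therefore bounded in absolute value by $A(1+A)/g(\gamma_0)$, which is $\pi$-integrable because $\int g\,dm<\infty$. When $g(\gamma_0)>0$, the numerator equals $(g(\gamma_s)-g(\gamma_0))/g(\gamma_0)+o(s)$. Fatou's lemma finishes the proof.
\end{proof}

\begin{lemma}\label{contact}
Let $\psi,f$ be Lipschitz, let $\gamma$ be a geodesic from $x$ to $y$, and put $P=t|D\psi|(|D\psi|-|Df|)$.
\begin{itemize}
\item[(a)] If $\psi-c_t(x,\cdot)$ has a maximum at $y$, and $y$ is regular for $\psi$ and $f$, then
$$\liminf_{s\downarrow0}\frac{(f-\psi)(\gamma_{1-s})-(f-\psi)(y)}s\geq P(y).$$
\item[(b)] If $\psi+c_t(\cdot,y)$ has a minimum at $x$, and $x$ is regular for $\psi$ and $f$, then
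$$\liminf_{s\downarrow0}\frac{(\psi-f)(\gamma_s)-(\psi-f)(x)}s\geq P(x).$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $\ell=d(x,y)$. In case (a), maximality and the triangle inequality give
$$\psi(y)-\psi(\gamma_{1-s})\geq\frac{(2s-s^2)\ell^2}{2t},\qquad \psi(y')-\psi(y)\leq\frac{(\ell+d(y,y'))^2-\ell^2}{2t}.$$
So at $y$ the backward slope of $\psi$ is at least $\ell/t$, and the forward slope is at most $\ell/t$. Hence $\ell=t|D\psi|(y)$. Now combine the first inequality with $f(y)-f(\gamma_{1-s})\leq s\ell|Df|(y)+o(s)$. Case (b) is the same argument with the orientation reversed.
\end{proof}

\begin{lemma}\label{pen}
Let $S,V$ be compact sets with $m(V)>0$. Let $\mu_0$ be a probability measure on $S$, let $f$ be continuous on $V$, and let $\e>0$. There are a probability measure $g^2m$ on $V$, with $g\geq0$, and a coupling $\sigma$ of $\mu_0$ and $g^2m$, such that the functions
$$\chi(x)=\esssup_{y\in V}\{f(y)-\e g(y)-c_t(x,y)\},\qquad\psi(y)=\min_{x\in S}\{\chi(x)+c_t(x,y)\}$$
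satisfy
$$\e g=(f-\psi)_+\ \text{ a.e.\ on }V,\qquad\psi(y)-\chi(x)=c_t(x,y)\ \ \sigma\text{-a.e.}$$
\end{lemma}

\begin{proof}
Consider the probability measures $\sigma$ on $S\times V$ with first marginal $\mu_0$ and second marginal $\varrho m$, where $\varrho\in L^{3/2}(V)$. By weak compactness, the functional
$$\int\big(f(y)-c_t(x,y)\big)d\sigma-\frac{2\e}3\int\varrho^{3/2}dm$$
has a maximizer $\sigma$. Put $g=\sqrt\varrho$ and $k=f-\e g$. Differentiating along the segment from $\sigma$ to another competitor $\sigma'$ gives
\begin{equation}\label{EL}
\int(k(y)-c_t)\,d\sigma'\leq\int(k(y)-c_t)\,d\sigma.
\end{equation}

The function $\chi$ is finite and Lipschitz. Using a countable dense subset of $S$, we see that $k\leq\psi$ a.e.\ on $V$. Hence
\begin{equation}\label{two}
k(y)\leq\psi(y)\leq\chi(x)+c_t(x,y)\quad\sigma\text{-a.e.}
\end{equation}
Split $S$ into finitely many Borel sets $S_i\ni x_i$ of small diameter. Send $\mu_0|_{S_i}$ uniformly onto a set of positive measure on which $k-c_t(x_i,\cdot)$ is close to $\chi(x_i)$. With such competitors, the left side of \eqref{EL} comes arbitrarily close to $\int\chi\,d\mu_0$. So both inequalities in \eqref{two} are equalities $\sigma$-a.e. In particular $\e g=f-\psi$ a.e.\ on $\{g>0\}$, while $f=k\leq\psi$ a.e.\ on $\{g=0\}$.
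\end{proof}

We now prove Theorem \ref{super} by contradiction. Write $w=w_L$, fix $a>2K$, and put
$$I(f)=\E(f)+a\int_{B_4}f\,dm.$$
By Lemma \ref{lin} and \eqref{slope}, and since $a>2K$ is arbitrary, it suffices to show that $I(w+\phi_0)\geq I(w)$ for all Lipschitz $\phi_0\geq0$ with compact support in $E_L$. Suppose that this fails for some $\phi_0$, and let $V=\supp\phi_0$.

Let $\mathcal A$ be the convex set of Lipschitz functions $f$ with $f=w$ off $V$ and $w\leq f\leq1$ on $V$. For small $\tau>0$ we have $w+\tau\phi_0\in\mathcal A$, so $\inf_{\mathcal A}I<I(w)$ by convexity. By Mazur's lemma, some minimizing sequence converges in $L^2(V)$ to a function $h_0\geq w$. By (D1), $h_0$ is not a.e.\ equal to $w$.

Since $V$ is the closure of an open set, we can define
$$h(y)=\lim_{r\to0}\ \esssup_{V\cap B^+_r(y)}h_0\qquad(y\in V).$$
Then $h$ is upper semicontinuous, $w\leq h\leq1$, and $h_0\leq h$ a.e. Moreover $\esssup_V(h_0-k)=\max_V(h-k)$ for every continuous $k$. In particular
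$$\delta:=\max_V(h-w)>0.$$
With $b_t=L^2t/2$, define the Lipschitz functions
$$H(x)=\max_{y\in V}\{h(y)-Ld(x,y)\},\qquad H_t(x)=\max_{y\in V}\{h(y)-c_t(x,y)\}-b_t.$$
Since $Ld=\inf_{t>0}(c_t+b_t)$, the function $H$ is the supremum of the $H_t$ over rational $t>0$. We show next that each $H_t$ is strictly subharmonic where it exceeds $u$.

\begin{lemma}\label{sub}
Let $\phi\geq0$ be Lipschitz, with compact support $S$ contained in $\{x\in B_4:H_t(x)>u(x)\}$. Then
$$\E(H_t-\phi)-\E(H_t)\geq(a-2K)\int\phi\,dm.$$
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\mu_0$ be a probability measure on $S$ with bounded density. We claim that there is a probability measure $\mu_1$ on $V$ such that
\begin{equation}\label{claim1}
\Ent(\mu_1)\leq\Ent(\mu_0)-t(a-K),\qquad W^2(\mu_0,\mu_1)\leq2t,
\end{equation}
and such that every optimal coupling of $\mu_0$ and $\mu_1$ is concentrated on the pairs with
\begin{equation}\label{claim2}
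h(y)-c_t(x,y)=H_t(x)+b_t.
\end{equation}

For $\e>0$ choose $f\in\mathcal A$ with
$$I(f)\leq\inf_{\mathcal A}I+\e^3,\qquad\|f-h_0\|_{L^1(V)}\leq\e^3.$$
Let $g,\chi,\psi,\sigma^\e$ be given by Lemma \ref{pen}, and put $\mu_1^\e=g^2m$. Since $\|g\|_{L^2}=1$, we have $f-\e g\to h_0$ in $L^1(V)$ as $\e\to0$. The essential supremum is lower semicontinuous under this convergence, and the functions $\chi$ are equi-Lipschitz on $S$. Hence
\begin{equation}\label{chi}
\chi\geq H_t+b_t-o(1)\quad\text{uniformly on }S.
\end{equation}
For small $\e$ it follows that $\chi\geq u+b_t\geq0$ on $S$. Therefore, for every $y\in X$,
$$\psi(y)\geq\min_{x\in S}\{u(x)+b_t+c_t(x,y)\}\geq w(y).$$
So the Lipschitz function $\zeta=(f-\psi)_+$ vanishes off $V$ and satisfies $0\leq\zeta\leq1$. We may take $g=\zeta/\e$ everywhere, and then $\int\zeta^2dm=\e^2$.

The function $f-\zeta^2/2$ lies between $\min\{f,\psi\}$ and $f$, so it belongs to $\mathcal A$. Its differential is $(1-\zeta)Df+\zeta D\psi$. By convexity and the choice of $f$,
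\begin{align}
-\e^3\leq I(f-\zeta^2/2)-I(f)&\leq\int\frac\zeta2\big(|D\psi|^2-|Df|^2\big)dm-\frac{a\e^2}2\notag\\
&\leq\int\zeta|D\psi|\big(|D\psi|-|Df|\big)dm-\frac{a\e^2}2.\label{test}
\end{align}

We have $\psi(y)-\chi(x)\leq c_t(x,y)$ on $S\times X$, with equality $\sigma^\e$-a.e. Hence $\sigma^\e$ is optimal, and equality holds a.e.\ for every optimal coupling of $\mu_0$ and $\mu_1^\e$. For almost all such pairs, $\psi-c_t(x,\cdot)$ has a maximum at $y$, and $c_t(x,y)\leq\psi(y)<f(y)\leq1$. In particular $W^2(\mu_0,\mu^\e_1)\leq2t$.

Take $\pi$ from Theorem \ref{conv} for the pair $\mu_0,\mu_1^\e$, and apply Lemma \ref{tangent} to the curves $s\mapsto\gamma_{1-s}$. Since $\mu_1^\e\ll m$, Lemma \ref{contact}(a) applies $\pi$-a.e. Using \eqref{test}, we get
\begin{align*}
\Ent(\mu_0)-\Ent(\mu_1^\e)+Kt&\geq\liminf_{s\downarrow0}\frac{\Ent(\mu^\e_{1-s})-\Ent(\mu_1^\e)}s\\
&\geq\frac{2t}{\e^2}\int\zeta|D\psi|\big(|D\psi|-|Df|\big)dm\geq t(a-2\e).
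\end{align*}

Along a sequence $\e\to0$, the $\sigma^\e$ converge weakly to a coupling $\sigma$ of $\mu_0$ and some $\mu_1$. Then \eqref{claim1} follows by lower semicontinuity. Since $g^2\leq\e^{-2}$, and $f>\psi$ on $\{g>0\}$,
$$\int h\,d\mu_1^\e\geq\int f\,d\mu_1^\e-\e\geq\int\chi\,d\mu_0+\int c_t\,d\sigma^\e-\e.$$
By \eqref{chi} and the upper semicontinuity of $h$,
$$\int h\,d\mu_1\geq\int(H_t+b_t)\,d\mu_0+\int c_t\,d\sigma.$$
On the other hand, $h(y)\leq H_t(x)+b_t+c_t(x,y)$ on $X\times V$. So \eqref{claim2} holds a.e.\ for every optimal coupling, and the claim is proved.

\smallskip
\emph{Step 2.} We may assume $\phi\not\equiv0$. For $\beta>0$ let $\Theta(r)=\sqrt{r+\beta}-\sqrt\beta$. Apply Step 1 to $\mu_0=g^2m$, where now $g=\Theta(\phi)/\|\Theta(\phi)\|_{L^2}$, and take $\pi$ from Theorem \ref{conv} for the pair $\mu_0,\mu_1$. By \eqref{claim1},
$$\limsup_{s\downarrow0}\frac{\Ent(\mu_s)-\Ent(\mu_0)}s\leq-t(a-2K).$$
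By \eqref{claim2}, the function $H_t+c_t(\cdot,\gamma_1)$ has a minimum at $\gamma_0$ for $\pi$-a.e.\ $\gamma$. Apply Lemma \ref{tangent}, and Lemma \ref{contact}(b) with $\psi=H_t$ and $f=H_t-\phi$. This gives
$$\int2\Theta(\phi)\Theta'(\phi)\,|DH_t|\big(|D(H_t-\phi)|-|DH_t|\big)dm\geq(a-2K)\int\Theta(\phi)^2dm.$$
As $\beta\to0$, we have $2\Theta(\phi)\Theta'(\phi)\to1_{\{\phi>0\}}$ and $\Theta(\phi)^2\to\phi$ boundedly. The lemma follows from the inequality $r(r'-r)\leq(r'^2-r^2)/2$.
\end{proof}

\noindent{\it Proof of Theorem \ref{super}.} Choose $0<\kappa<\min\{\delta,\min_V(u-w)\}$ and set
$$O=\{x\in B_4:H(x)>u(x)+\delta-\kappa\}.$$
Since $H>0$ on $O$, \eqref{inside} gives $O\subset B_{7/2}$. The open set $O$ is not empty. Indeed, take $y_0\in V$ with $h(y_0)=w(y_0)+\delta$, and a minimizer $x_0$ for $w(y_0)$. Then $H(x_0)\geq u(x_0)+\delta$, and $x_0\in B_{7/2}$ by \eqref{inside}.

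For $x\in O$, a maximizer $y$ for $H(x)$ differs from $x$. Otherwise we would have $H(x)=h(x)\leq w(x)+\delta<u(x)+\delta-\kappa$. Thus $H$ grows at rate $L$ along a geodesic from $x$ to $y$. Since also $H(x')-H(x)\leq Ld(x,x')$ for all $x'$, we obtain
\begin{equation}\label{slopeH}
|DH|=L\quad\text{a.e.\ on }O.
\end{equation}

Let $\phi\geq0$ be Lipschitz with compact support in $O$. Let $\tau>0$ be so small that $G_0=H-\tau\phi$ exceeds $u$ on $\supp\phi$. Enumerate the positive rationals as $t_1,t_2,\dots$, and put $G_j=\max\{G_{j-1},H_{t_j}\}$. The function $G_j-G_{j-1}=(H_{t_j}-G_{j-1})_+$ is supported in $\supp\phi\cap\{H_{t_j}\geq G_0\}$, and $H_{t_j}>u$ on this set. By (D1) and Lemma \ref{sub},
$$\E(G_{j-1})-\E(G_j)=\E(\min\{G_{j-1},H_{t_j}\})-\E(H_{t_j})\geq(a-2K)\int(G_j-G_{j-1})\,dm.$$
Sum over $j$. Since $G_j\uparrow H$, lower semicontinuity gives
$$\E(H-\tau\phi)-\E(H)\geq(a-2K)\tau\int\phi\,dm.$$

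Let $\Phi=(H-u-\delta+\kappa)_+$ on $B_4$, extended by zero. Lemma \ref{lin} applies to $H$ on $O$ with the test functions $(\Phi-\beta)_+$, $\beta>0$. Letting $\beta\to0$, we obtain
$$L\int_O(|Du|-L)\,dm\geq(a-2K)\int\Phi\,dm>0.$$
On the other hand, comparing $u$ with $u+\Phi$ and using \eqref{slopeH} gives $\int_O|Du|^pdm\leq L^pm(O)$. By H\"older's inequality, $\int_O|Du|\,dm\leq Lm(O)$. This is a contradiction.\qed

\section{Proof of Theorems \ref{main1} and \ref{main2}}

We keep the assumptions of Section 3. For $r\geq0$ let $\omega(r)=(r^{p-1}-1)(r-1)$. Then
\begin{equation}\label{omega}
\omega(r)\geq c\min\{1,(r-1)^2\},\qquad r^p\leq C(1+\omega(r)).
\end{equation}

\begin{lemma}\label{cacc}
Let $L\geq2\rho$ and $A\geq1$. Let $0\leq\eta\leq1$ be Lipschitz, with compact support in $B_3$ and $|D(\pm\eta)|\leq A$. Put $\ell=L^{-1}\max_{\supp\eta}(u-w_L)$. Then
$$\int_{E_L}\eta^p\,\omega\Big(\frac{|Du|}L\Big)dm\leq CA^p\,\ell\;m(E_L\cap\supp\eta).$$
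\end{lemma}

\begin{proof}
Write $z=u-w_L$, $r=|Du|/L$ and $v=m(E_L\cap\supp\eta)$. Note that $\ell\leq1/L\leq1$.

Apply Theorem \ref{super} to $\phi=\eta^p(z-\beta)_+$ with $\beta>0$. On $\{z>\beta\}$ we have
$$D(w_L+\phi)=(1-\eta^p)Dw_L+\eta^pDu+p(z-\beta)\eta^{p-1}D\eta.$$
Using \eqref{slope} and $2K\leq L$, and letting $\beta\to0$, we obtain
\begin{equation}\label{first}
\int_{E_L}\eta^p(1-r)\,dm\leq(p+1)A\ell v.
\end{equation}

Next compare $u$ with $u-\tau\eta^pz$ for $0<\tau<1$. The two differentials agree a.e.\ off $E_L$, while on $E_L$
$$|D(u-\tau\eta^pz)|\leq|Du|+\tau L\big(\eta^p(1-r)+pA\ell\eta^{p-1}\big).$$
Minimality and differentiation at $\tau=0$ give
\begin{equation}\label{second}
\int_{E_L}\eta^pr^{p-1}(r-1)\,dm\leq pA\ell\int_{E_L}(\eta r)^{p-1}dm.
\end{equation}

The left sides of \eqref{first} and \eqref{second} add up to $\int_{E_L}\eta^p\omega(r)\,dm$, which is finite. By Young's inequality, \eqref{omega} and $\ell\leq1$,
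$$pA\ell(\eta r)^{p-1}\leq\tfrac12\eta^p\omega(r)+CA^p\ell\quad\text{on }\supp\eta.$$
Absorbing the first term proves the lemma.
\end{proof}

\begin{theorem}\label{lip}
In the normalized situation, suppose that $0\leq u\leq1$ on $\overline{B_4}$. Then $u(y)-u(x)\leq C(N,p,\rho)\,d(x,y)$ for all $x,y\in B_1$.
\end{theorem}

\begin{proof}
Let $L\geq2\rho$, to be chosen below. For $k\geq0$ set
$$L_k=(2-2^{-k})L,\quad R_k=1+2^{-k},\quad s_k=2^{-k-2},\quad Y_k=\frac{m(E_{L_k}\cap B_{R_k})}{m(B_4)}.$$
Let $\eta_k=\min\{1,(R_k-s_k-d(o,\cdot))_+/s_k\}$. Then $\eta_k=1$ on $B_{R_{k+1}}$ and $|D(\pm\eta_k)|\leq\rho/s_k$. Put
$$\ell_k=L_k^{-1}\max_{\supp\eta_k}(u-w_{L_k})\leq1/L.$$

For every $b\geq0$, one of the numbers $|b/L_k-1|$ and $|b/L_{k+1}-1|$ is at least $2^{-k-3}$. By \eqref{omega},
$$\omega(b/L_k)+\omega(b/L_{k+1})\geq c\,4^{-k}.$$
Since $w_{L_{k+1}}\geq w_{L_k}$, we have $E_{L_{k+1}}\subset E_{L_k}$, and the number $\ell$ of Lemma \ref{cacc} for $L_{k+1}$ and $\eta_k$ is at most $\ell_k$. Apply that lemma at both levels $L_k$ and $L_{k+1}$, and add the results. This gives
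\begin{equation}\label{rec}
Y_{k+1}\leq C\,2^{(p+2)k}\ell_kY_k.
\end{equation}

We now bound $\ell_k$ in terms of $Y_k$. Suppose $\ell_k>0$, and let $y\in\supp\eta_k$ attain the maximum defining it. If $d(y,y')<r\leq s_k$, then $y'\in B_{R_k}$. By Theorem \ref{harn}(c),
$$(u-w_{L_k})(y')\geq L_k\ell_k-Cr^\alpha-L_kr\geq L_k\big(\ell_k-(C+1)r^\alpha\big).$$
Hence $B^+_r(y)\subset E_{L_k}\cap B_{R_k}$ for $r=c\,s_k\ell_k^{1/\alpha}$. Theorem \ref{harn}(a) then yields $\ell_k\leq C2^kY_k^{\alpha/N}$. Take the geometric mean with $\ell_k\leq1/L$ and insert the result in \eqref{rec}:
$$Y_{k+1}\leq C_0L^{-1/2}Q^kY_k^{1+\theta},\qquad Q=2^{p+3},\quad\theta=\frac\alpha{2N},\quad C_0=C_0(N,p,\rho).$$

Choose $L=L(N,p,\rho)\geq2\rho$ with $C_0L^{-1/2}\leq Q^{-1/\theta}$. Since $Y_0\leq1$, induction gives $Y_k\leq Q^{-k/\theta}\to0$. The open set $E_{2L}\cap B_1$ is contained in every $E_{L_k}\cap B_{R_k}$. It therefore has measure zero, and so it is empty. Thus $u(y)=w_{2L}(y)\leq u(x)+2Ld(x,y)$ for $x,y\in B_1$.
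\end{proof}

\noindent{\it Proof of Theorems \ref{main1} and \ref{main2}.} Let $x\in B^+_R(o)$ and $r=\frac15\min\{R,K^{-1/2}\}$. Then $B^+_{5r}(x)\subset B^+_{2R}(o)$. After dividing the distance by $r$ and taking $x$ as base point, we are in the normalized situation. By Theorem \ref{harn}(b), Theorem \ref{lip} applies to $u/(Cu(x))$. In the original metric it gives
$$u(y')-u(y)\leq\frac{Cu(x)}r\,d(y,y')\qquad\text{for }y,y'\in B_r^+(x).$$
Since $1/r\leq5(1+\sqrt KR)/R$, this proves the estimate of Theorem \ref{main2} and the bound for $F(x,\nabla\log u)$. The remaining bound in Theorem \ref{main1} follows from $F^*(x,-\xi)\leq\rho F^*(x,\xi)$. Applying the argument to small balls about any point of the domain shows that $u$ is locally Lipschitz.\qed

\medskip
\noindent{\it Proof of Corollary \ref{c1}.} We may assume that the oscillation is finite. Apply the theorems to $u-\inf_{B^+_{2R}(o)}u+\e$, and let $\e\to0$.\qed

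\medskip
\noindent{\it Proof of Corollary \ref{c2}.} For positive $u$, let $R\to\infty$ in the theorems. For the other two statements, let $R\to\infty$ in Corollary \ref{c1}.\qed

\medskip
\noindent{\it Proof of Corollary \ref{c3}.} With the dual norm and Lebesgue measure, $\R^n$ is a $CD(0,n)$ space \cite{V}. Its minimal weak upper gradient is $\|Du\|$.\qed

\section{Examples}

\begin{example}\label{ex1}
On $\R^n$ with Lebesgue measure, let $F^*(\xi)=|\xi|+b\xi_1$ with $0\leq b<1$. Then $Ric_n=0$, and the reversibility is $\rho=(1+b)/(1-b)$. The ball $B^+_{2R}(0)$ is the Euclidean ball of radius $2R$ centred at $2Rbe_1$. The function $u=x_1+2R(1-b)$ is positive and $p$-harmonic there, and $F^*(D\log u)(0)=\rho/(2R)$. So the constant in Theorem \ref{main1} is at least $\rho/2$.
\end{example}

\begin{example}\label{ex2}
Consider the Funk metric on the unit ball of $\R^n$, given by $F^*(x,\xi)=|\xi|-x\cdot\xi$, with Lebesgue measure. It is forward complete, and for $N>n$ it satisfies $Ric_N\geq-K$ with $K=\frac{n-1}4+\frac{(n+1)^2}{4(N-n)}$ \cite{Oh2}. The function
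$$u=(1-x_1)^{-n/(p-1)}-2^{-n/(p-1)}$$
is positive. Its flux $F^*(Du)^{p-1}\partial_\xi F^*(Du)$ is a constant multiple of $(1-x_1)^{-n}(e_1-x)$, which is divergence free. So $u$ is $p$-harmonic on the whole manifold. But $F^*(D\log u)\to\infty$ as $x\to-e_1$. Thus on this manifold the estimate fails for every constant that is independent of the ball.
\end{example}

\begin{example}\label{ex3}
Let $X=\R\times\R^3$, with points $(s,y)$, norm $F(V_0,V')=\max\{|V_0|,|V'|\}$ and measure $m=e^sds\,dy$. Let $N>4$ and $K=1/(N-4)$. For smooth strongly convex norms $F_j\geq F$ converging to $F$, we have $Ric_N(V)=-KV_0^2\geq-KF_j^2(V)$. By the stability of the curvature-dimension condition \cite{V}, $X$ is a $CD(-K,N)$ space.

Below, $\nabla$ and $\Delta$ are the Euclidean operators on $\R^3$. Every smooth $u=u(y)$ with $|\Delta u|\leq|\nabla u|$ is harmonic on $X$. Indeed, $Z=(-\Delta u,\nabla u)$ is then a subgradient of $\frac12F^{*2}=\frac12(|\xi_0|+|\xi'|)^2$ at $Du$, and ${\rm div}(e^sZ)=0$.

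Let $\chi$ be the convolution of $e^{-|y|/2}/|y|$ with a nonzero, nonnegative radial function in $C_c^\infty(\R^3)$, and put $G=e^{y_1/2}\chi$. Then $\Delta G=\partial_1G-f$ with $0\leq f\in C_c^\infty$. Outside a ball, $G$ is a positive multiple of $e^{(y_1-|y|)/2}/|y|$. Let $u=e^{y_1}+\e G$, so that $u>0$ and $\Delta u=\partial_1u-\e f$. For small $\e>0$ we have $\partial_1u\geq\e f$ on $\supp f$. Hence $|\Delta u|\leq|\nabla u|$ everywhere.

At $y=(-r,0,0)$ with $r$ large, $\partial_1u=u+\e G/r>u$. So $\sup_X|D\log u|>1$. The function $u$ does not depend on $N$, while $(N-1)K\to1$ as $N\to\infty$. Therefore $\sup_X|D\log u|>\sqrt{(N-1)K}$ for all large $N$.
\end{example}

\end{document}
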